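\documentclass[leqno,12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\G{{\mathbb G}}
\def\F{{\mathbb F}}
\def\O{{\mathcal O}}
\def\p{{\mathfrak p}}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}

\title{\uppercase{Dense sets of rational points which lift to a ramified cover}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Corvaja and Zannier asked whether a smooth projective variety over a number field, whose rational points are Zariski-dense, always has the weak Hilbert Property. We show that the answer is negative.

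We write down {\it a smooth projective fourfold over $\Q$ whose rational points are Zariski-dense and all lift to one ramified double cover}. There are counterexamples {\it over every number field, in every dimension $\ge 4$}, and a single variety can be a counterexample along a whole cyclotomic tower. The construction is elementary. It starts from two rational functions on an elliptic curve whose values always have coprime denominators.

We also consider integral points. For {\it every} ring of $S$-integers we exhibit a smooth simply connected affine variety whose integral points are Zariski-dense and thin; Corvaja and Zannier recently found such a variety over $\Z$. The case of simply connected projective varieties remains open; we observe that a positive answer there would force the ranks of elliptic curves to be unbounded.
\end{abstract}

\section{Introduction}

This paper deals with the following problem: {\it if the rational points of a smooth projective variety are Zariski-dense, can they all come from a ramified cover?}

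On the line they cannot, by Hilbert's Irreducibility Theorem. On an elliptic curve of positive rank they do all come from finitely many {\it unramified} covers of degree $>1$, by the weak Mordell--Weil theorem, but by Faltings' theorem a ramified cover accounts for only finitely many of them. {\sc Corvaja} and {\sc Zannier} \cite{CZ1} put forward the idea that, in any dimension, unramified covers are the only obstruction to a theorem of Hilbert's type. We shall see that this is not so.

\smallskip

Here is the basic example. Consider the system
\begin{equation}\label{E.X}
\left\{
\begin{aligned}
z_1^2&=2-r_1^4, &\qquad y_1^2&=x_1^3-r_1^2x_1^2+x_1,\\
z_2^2&=2r_2^4-1, &\qquad y_2^2&=x_2^3-r_2^2x_2^2+x_2,\\
w^2&=x_1x_2\neq 0. &&
\end{aligned}
\right.
\end{equation}
It defines an irreducible variety of dimension $4$, with the following three properties.

\smallskip

$\bullet$ The rational solutions are Zariski-dense.

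$\bullet$ In every rational solution, $x_1$ is a perfect square.

$\bullet$ On any smooth projective model, the function $x_1$ has odd order along some divisor.

\smallskip

The first two properties recall the Olympiad problem on the integral values of $(x^2+y^2)/(xy+1)$, which is exploited in \cite[\S 6]{CZ2}. Here, however, no variable is required to be an integer.

\medskip

{\tt Thin sets}. Let $X$ be a smooth, geometrically irreducible variety over a number field $k$. A {\it cover} of $X$ is a finite surjective morphism $\pi:Y\to X$ over $k$, with $Y$ normal and irreducible. It is {\it ramified} if it is not \'etale. A subset of $X(k)$ is {\it thin} (resp. {\it strongly thin}) if, outside a proper closed subset of $X$, it is contained in a finite union of sets $\pi(Y(k))$, where the $\pi$ are covers of degree $>1$ (resp. ramified covers). One says that $X$ has the {\it Hilbert Property} (resp. the {\it weak Hilbert Property}) over $k$ if $X(k)$ is not thin (resp. not strongly thin). For smooth projective varieties both properties are birational invariants; see \cite[Prop. 3.1]{CDJLZ}.

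The two `Question-Conjectures' of \cite{CZ1} read as follows, in the form given to them in the survey \cite{FJ}. In both, $X$ is smooth and projective over a number field $k$, and $X(k)$ is Zariski-dense.

\smallskip

{\tt Question 1}. {\it If $X_{\overline k}$ is simply connected, does $X$ have the Hilbert Property over $k$?}

\smallskip

{\tt Question 2}. {\it Does $X$ have the weak Hilbert Property over $k$?}

\smallskip

\noindent The first question is a special case of the second.

\subsection{Our main results}

We answer Question 2 in the negative.

\begin{theorem}\label{T.Q}
Let $X/\Q$ be a smooth projective variety birational to the fourfold \eqref{E.X}, and let $Y$ be the normalization of $X$ in $\Q(X)(\sqrt{x_1})$. Then $X(\Q)$ is Zariski-dense, $Y\to X$ is a ramified cover of degree $2$, and the map $Y(\Q)\to X(\Q)$ is surjective.
\end{theorem}

The field $\Q$ plays no special role:

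\begin{theorem}\label{T.k}
For every number field $k$ and every $n\ge 4$, there is a smooth projective geometrically irreducible variety $X/k$ of dimension $n$ such that $X(k)$ is Zariski-dense and strongly thin.
\end{theorem}

More precisely, an elliptic curve of rank $r\ge 1$ over $k$ yields such a variety in every dimension $\ge 2r+2$. To reach dimension $4$ we use the theorem of {\sc Koymans--Pagano} \cite{KP} and {\sc Zywina} \cite{Zy} that every number field carries an elliptic curve of rank exactly one.

\smallskip

It was already suggested in \cite{CZ1} that a finite extension of the ground field might be needed for a positive answer. Our results show that this precaution is necessary. The next theorem shows that such an extension may have to be rather special.

\begin{theorem}\label{T.tower}
Let $E/k$ be an elliptic curve of positive rank and let $r\ge 1$. There is a smooth projective geometrically irreducible variety $X/k$, with $X(k)$ Zariski-dense, such that $X(k')$ is strongly thin for every finite extension $k'/k$ with ${\rm rank}\, E(k')\le r$.
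\end{theorem}

For an elliptic curve $E/\Q$ and an integer $M\ge 1$, the group $\bigcup_n E(\Q(\zeta_{M^n}))$ is finitely generated, by the work of {\sc Kato} and {\sc Rohrlich} \cite[Thm. 14.4]{Ka}. Hence:

\begin{corollary}
For every $M\ge 1$ there is a smooth projective variety over $\Q$, with Zariski-dense rational points, which fails the weak Hilbert Property over all the fields $\Q(\zeta_{M^n})$, $n\ge 0$.
\end{corollary}

\subsection{Integral points and simply connected varieties}

In \cite[Thm. 1.9]{CZ2}, {\sc Corvaja} and {\sc Zannier} show that the affine surface $x^2+y^2=z(xy+1)$ is simply connected and that its points over $\Z$ are Zariski-dense and thin. As they point out, that surface recovers the Hilbert Property over any ring of $S$-integers with infinitely many units. In higher dimension the phenomenon occurs over every such ring. Throughout, $S$ is a finite set of places of $k$ containing the archimedean ones.

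\begin{theorem}\label{T.int}
For $N\ge 1$, let $V_N\subset\A^{2N+1}$ be defined by the simultaneous Pell equations
\begin{equation}\label{E.Pell}
a_i^2-d\,b_i^2=1,\qquad i=1,\ldots,N,
\end{equation}
in the unknowns $d,a_i,b_i$. Then $V_N$ is smooth and geometrically irreducible, $V_N(\C)$ is simply connected, and $V_N(\Z)$ is Zariski-dense. For every number field $k$ and every $S$ with $|S|\le N-2$, the set $V_N(\O_S)$ is thin.
\end{theorem}

The proof rests on the fact that the Pell groups have rank bounded independently of $d$. For quadratic twists of an elliptic curve no such bound is known, and the same argument gives only the following.

\begin{proposition}\label{P.Kummer}
If Question 1 has a positive answer over $k$, then every elliptic curve over $k$ has quadratic twists of arbitrarily large rank.
\end{proposition}

So Question 1 is in conflict with the heuristics of \cite{PPVW}, according to which ranks over $\Q$ are bounded. This simple observation is the analogue, for the Hilbert Property, of a theorem of {\sc Holmes} and {\sc Pannekoek} \cite{HP} on weak approximation for Kummer varieties.

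\subsection{The weak Hilbert Property: earlier work}

Question 2 has a positive answer for curves, and for abelian varieties by a theorem of {\sc Corvaja, Demeio, Javanpeykar, Lombardo} and {\sc Zannier} \cite{CDJLZ}. The weak Hilbert Property has also been established for various K3 surfaces \cite{CZ1}, \cite{De}, for products \cite{CDJLZ}, and for several kinds of fibrations \cite{Ja}, \cite{Pe}. An example in \cite{CZ1} shows that it can fail for singular varieties. For smooth ones the question is listed as open in \cite{FJ}.

\smallskip

{\tt Diophantine definitions}. The work closest to ours comes from another direction. Following the announced solution of Hilbert's tenth problem over $\Q$ \cite{OA}, recent preprints prove that $\Z$ is Diophantine in $\Q$; see \cite{ZQ}, \cite{BB}, and also \cite{KPV}. The mere existence of some counterexample to Question 2 over $\Q$ can be deduced from this, and we claim no priority for the deduction, which runs as follows.

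Every recursively enumerable set is then Diophantine in $\Q$, so $\{2^{n!}:n\ge1\}=f(V(\Q))$ for some affine algebraic set $V$ and some polynomial $f$. Take a smooth projective model of a component of the closure of $V(\Q)$ on which $f$ is non-constant. For a large prime $\ell$, the function $f^{1/\ell}$ defines a ramified cover of it, while all but finitely many of the numbers $2^{n!}$ are $\ell$-th powers.

That route produces an unspecified variety, of uncontrolled dimension, and depends on deep results in the arithmetic of elliptic curves. The present paper is independent of it. The arithmetic needed for Theorem \ref{T.Q} is one $2$-descent, on a curve studied by Fermat.

\subsection{A more detailed overview of the paper}

{\tt The idea}. The fourfold $X$ of Theorem \ref{T.Q} is fibred in abelian surfaces over an abelian surface $B$, the product of the two quartic curves in \eqref{E.X}. The cover $Y\to X$ is branched along a divisor, but this divisor lies above a {\it finite} subset $Z\subset B$, where $r_1$ and $r_2$ both have a pole. Now $B$ is the square of an elliptic curve of rank one, and this prevents its rational points from reducing into $Z$ modulo any prime. So the argument of Chevalley and Weil applies as if the cover were unramified.

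In the language of {\sc Hassett} and {\sc Tschinkel} \cite{HT}, all the rational points of $B$ are integral on the punctured surface $B-Z$. The reason is the same as for the classical fact that $\gcd(a^m-1,a^n+1)$ divides $2$ when $m$ is odd. The other ingredient, that coprime numbers whose product is a square are themselves squares, may be compared with \cite[Example 1.8]{CZ2}.

\smallskip

In \S\ref{S.coprime} we produce values with coprime denominators. In \S\ref{S.constr} we turn any such system of values into a variety without the weak Hilbert Property. Theorems \ref{T.Q}, \ref{T.k} and \ref{T.tower} are proved in \S\ref{S.proofs}, and the simply connected varieties are treated in \S\ref{S.sc}.

\smallskip

{\tt What remains open}. Our projective examples map onto abelian varieties, so they do not settle Question 1, nor the problem on projective surfaces raised in \cite[\S 6]{CZ2}. We have no counterexample to Question 2 in dimension $2$ or $3$. Finally, we do not disprove the `potential' form of Question 2, in which an arbitrary finite extension of $k$ is allowed \cite{CDJLZ}.

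\section{Coprime values of rational functions on elliptic curves}\label{S.coprime}

We say that finitely many elements of $k$ {\it have no common pole outside $S$} if, for each prime $\p\notin S$, at least one of them is $\p$-integral.

Let $E$ be an elliptic curve $v^2=u^3+au+b$ over $k$. Let $S_E$ consist of the archimedean places, the primes above $2$, and the primes at which $a$ or $b$ is not integral or the discriminant is not a unit. For $\p\notin S_E$, reduction modulo $\p$ is a homomorphism $P\mapsto \bar P$ from $E(k)$ to a finite group. For $P\neq O$ we have
\begin{equation}\label{E.red}
\begin{aligned}
\ord_\p u(P)<0\ &\Longrightarrow\ \bar P=O,\\
\ord_\p v(P)>0\ &\Longrightarrow\ \bar P \hbox{ has order exactly } 2.
\end{aligned}
\end{equation}

\subsection{Fermat's quartic}

The curve $z^2=2-r^4$ comes from a problem of Fermat on right triangles, and its rational points were described by Lagrange (see \cite{We}). The first values of $r$ are $\pm 1$, $\pm 1/13$, $\pm 1343/1525$.

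\begin{lemma}\label{L.Fermat}
The curve $z^2=2-r^4$ has infinitely many rational points. If $(r,z)$ and $(r',z')$ are any two of them, no prime divides both the denominator of $r$ and the numerator of $r'$.
\end{lemma}

\begin{proof}
Note that $r\neq 0$ at every rational point. Let $E$ be the curve $v^2=u^3-2u$, and let $T=(0,0)$. The map $(r,z)\mapsto(-r^2,rz)$ sends the rational points of the quartic onto the points of $E(\Q)$ at which $-u$ is a non-zero square.

We use the descent by $2$-isogeny \cite[Ch. III]{ST}. Let $\alpha:E(\Q)\to\Q^*/\Q^{*2}$ be the homomorphism given by $\alpha(u,v)=u$ for $u\ne0$ and $\alpha(T)=-2$. Its image is contained in $\{\pm1,\pm2\}$, and it is the whole of this group because $(-1,1)\in E(\Q)$. On the isogenous curve $v^2=u^3+8u$ we have $u\ge 0$, so the corresponding image is $\{1,2\}$. Therefore the rank $\rho$ of $E(\Q)$ satisfies $2^\rho=4\cdot 2/4$, that is, $\rho=1$. As $E$ has $4$ points over $\F_3$ and $10$ points over $\F_5$, the torsion subgroup is $\{O,T\}$.

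The subgroup $\alpha^{-1}(\{\pm1\})$ has index $2$ and does not contain $T$. Hence it is infinite cyclic; let $R$ be a generator. Then $\alpha(R)=-1$, and the points at which $-u$ is a non-zero square are exactly the odd multiples of $R$. This proves the first assertion.

Let $mR$ and $m'R$ be the images of $(r,z)$ and $(r',z')$, and let $p$ be an odd prime. If $p$ divides the denominator of $r$, then $m\bar R=O$, so $\bar R$ has odd order. If $p$ divides the numerator of $r'$, then $m'\bar R=\bar T$, so $\bar R$ has even order. The two cannot happen together. Finally, $2$ does not divide the numerator of $r'$, for otherwise $\ord_2(z'^2)=1$.
\end{proof}

\subsection{Curves of any rank}

Over a general number field we use the following variant.

\begin{lemma}\label{L.rank}
Let $E/k$ have rank $r\ge1$, let $e$ be the order of the torsion subgroup of $E(k)$, and let $G_1,\ldots,G_r$ be a basis of the free abelian group $\Gamma=eE(k)$. Define rational functions of $(P_1,\ldots,P_{r+1})\in E^{r+1}$ by
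$$
s_i=u(2eP_i-G_i)\quad (1\le i\le r),\qquad s_{r+1}=\frac{1}{v(eP_{r+1})}.
$$
At every point of $E(k)^{r+1}$ where they are regular, their values have no common pole outside $S_E$.
\end{lemma}

\begin{proof}
Suppose that $\p\notin S_E$ is a common pole, and let $\bar\Gamma$ be the reduction of $\Gamma$ modulo $\p$. By \eqref{E.red}, $\bar G_i=2e\bar P_i\in 2\bar\Gamma$ for $i\le r$. Hence $\bar\Gamma=2\bar\Gamma$, and the finite group $\bar\Gamma$ has odd order. But, again by \eqref{E.red}, its element $e\bar P_{r+1}$ has order $2$.
\end{proof}

The functions in Lemma \ref{L.rank} depend on generators of $E(k)$. One can avoid this dependence by allowing several systems of functions.

\begin{lemma}\label{L.box}
Let $E/k$ be an elliptic curve and let $N\ge 3$. For $1\le i,j\le N$, define rational functions of $(P_1,\ldots,P_N)\in E^N$ by
$$
s_{ij}=u(P_i)\quad (i\neq j),\qquad s_{jj}=\frac1{v(P_j)}.
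$$
Let $k'/k$ be a finite extension with ${\rm rank}\,E(k')\le N-3$. For every point of $E(k')^N$ where these functions are regular, there is an index $j$ such that the values of $s_{1j},\ldots,s_{Nj}$ have no common pole outside the places above $S_E$.
\end{lemma}

\begin{proof}
Let $H\subset E(k')$ be generated by $P_1,\ldots,P_N$. It has rank at most $N-3$ and its torsion subgroup is generated by two elements, so $H/2H$ has dimension $<N$ over $\F_2$. Hence there is a relation $\sum c_iP_i=O$, with $c_i\in\Z$, in which some $c_j$ is odd. At a common pole of $s_{1j},\ldots,s_{Nj}$ not above $S_E$, we would have $\bar P_i=O$ for $i\ne j$, while $\bar P_j$ would have order $2$. This contradicts the relation.
\end{proof}

\section{From coprime values to strongly thin sets}\label{S.constr}

\subsection{A pencil of elliptic curves}

We shall use the curves
$$
F_s:\qquad y^2=x^3-s^2x^2+x,
$$
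which are elliptic for $s^4\neq 4$.

\begin{lemma}\label{L.pencil}
Let $K$ be a field of characteristic zero and let $s\in K$. Let $(x,y)\in K^2$ satisfy the equation of $F_s$, with $x\neq0$.

\smallskip
{\rm (i)} If $\nu:K^*\to\Z$ is a valuation and $\nu(s)\ge0$, then $\nu(x)$ is even.

{\rm (ii)} If $K=\R$, then $x>0$.

\smallskip
\noindent Moreover:

\smallskip
{\rm (iii)} If $s$ is transcendental over $\Q$, then $F_s(K)$ contains infinitely many points at which $x$ is a non-zero square.
\end{lemma}

\begin{proof}
(i) If $\nu(x)>0$, then $2\nu(y)=\nu(x)$. If $\nu(x)<0$, then $2\nu(y)=3\nu(x)$.

(ii) For $x<0$ the right-hand side of the equation is negative.

(iii) The duplication formula on $F_s$ is
$$
x(2Q)=\left(\frac{x(Q)^2-1}{2y(Q)}\right)^2 .
$$
Consider the point $\sigma=(s^2,s)\in F_s(\Q(s))$. Its specialization at $s=2$ is the point $(4,2)$ of $F_2$, whose double has abscissa $225/16$. By the Nagell--Lutz theorem this specialization has infinite order, hence so has $\sigma$. The points $2n\sigma$, $n\ge1$, have the required property.
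\end{proof}

\subsection{The construction}

Let $B$ be a smooth projective geometrically irreducible variety over $k$, with $B(k)$ Zariski-dense, and put $K=k(B)$. Let $s_{ij}\in K^*$ be given for $1\le i\le N$ and $1\le j\le m$. (For Theorems \ref{T.Q} and \ref{T.k} we shall have $m=1$, and the index $j$ may be ignored.) We assume:

\smallskip

(A) {\it For each $j$ there is a closed point $b_j\in B$ at which the functions $1/s_{1j},\ldots,1/s_{Nj}$ are all regular and vanish.}

\smallskip

\noindent In particular the $s_{ij}$ are non-constant, hence transcendental over $k$. Let $U\subset B$ be a dense affine open set on which they are all regular. Let $W$ be the variety over $U$ defined, for $1\le j\le m$, by
\begin{equation}\label{E.W}
\begin{aligned}
y_{ij}^2&=x_{ij}^3-s_{ij}^2x_{ij}^2+x_{ij},\quad x_{ij}\neq0 &\qquad &(1\le i\le N),\\
w_{ij}^2&=x_{1j}\,x_{ij} &&(2\le i\le N).
\end{aligned}
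\end{equation}

\begin{proposition}\label{P.geom}
Assume {\rm (A)}. Then:

\smallskip
{\rm (i)} $W$ is geometrically irreducible, of dimension $\dim B+mN$.

{\rm (ii)} $W(k)$ is Zariski-dense in $W$.

{\rm (iii)} If $X/k$ is a smooth projective variety birational to $W$, then each of the functions $x_{1j}$ has odd order along some prime divisor of $X$.
\end{proposition}

\begin{proof}
(i) Write $K(\mathbf x)$ for the field of rational functions over $K$ in the $mN$ variables $x_{ij}$. The variety $W$ is finite and flat over $U\times\G_{\rm m}^{mN}$, and is obtained by extracting the square roots of the elements
\begin{equation}\label{E.rad}
x_{ij}\,(x_{ij}^2-s_{ij}^2x_{ij}+1)\quad(i\ge1),\qquad\quad x_{1j}\,x_{ij}\quad (i\ge2).
\end{equation}
Since $s_{ij}^4\neq4$, each quadratic factor here has two distinct non-zero roots in $\overline K$. So the elements \eqref{E.rad} are multiplicatively independent modulo squares in $\overline K(\mathbf x)$. It follows that $W$ is geometrically integral, and so is the generic fibre $W_K$ of $W\to B$.

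\smallskip

(ii) The generic fibre $W_K$ is finite over a dense open subset of $\prod_{i,j}F_{s_{ij}}$. A $K$-point of this product lifts to $W_K(K)$ as soon as all its coordinates $x_{ij}$ are non-zero squares. By Lemma \ref{L.pencil}(iii) such points are Zariski-dense in the product. As $W_K$ is irreducible, $W_K(K)$ is dense in $W_K$.

Each point of $W_K(K)$ is a rational section of $W\to B$ defined over $k$. Since $B(k)$ is dense, the image of this section lies in the closure of $W(k)$. That closure therefore contains $W_K$, and so equals $W$.

\smallskip

(iii) Fix $j$, and let $\nu:K^*\to\Z$ be the valuation given by the order of vanishing at the smooth point $b_j$. It is trivial on $k$, and by (A) we have $\nu(s_{ij})\le-1$ for all $i$. Extend $\nu$ to $K(\mathbf x)$ by assigning the weights
$$
\nu(x_{ij})=1,\qquad \nu(x_{il})=0\quad (l\neq j),
$$
and defining the value of a polynomial to be the least value of its terms. The values of the elements \eqref{E.rad} with second index $j$ are
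$$
\min\{3,\ 2+2\nu(s_{ij}),\ 1\}=2+2\nu(s_{ij})\qquad\hbox{and}\qquad 2.
$$
For those with second index $l\neq j$, the values are $\min\{0,2\nu(s_{il})\}$ and $0$. All these numbers are even, and the residue characteristic is zero. Hence $\nu$ is unramified in $k(W)=k(X)$. It thus extends to a valuation $\tilde\nu:k(X)^*\to\Z$ with $\tilde\nu(x_{1j})=1$.

Since $X$ is projective, $\tilde\nu$ has a centre $\xi\in X$. Since $X$ is smooth, the local ring $\O_{X,\xi}$ is factorial. If $x_{1j}$ had even order along every prime divisor, we could write $x_{1j}=gh^2$ with $g$ a unit of $\O_{X,\xi}$ and $h\in k(X)^*$. Then $\tilde\nu(x_{1j})=2\tilde\nu(h)$ would be even, a contradiction.
\end{proof}

We now add an arithmetical hypothesis, relative to a finite extension $k'$ of $k$.

\smallskip

(B) {\it There is a finite set $S$ of places of $k'$ such that, for every $b\in U(k')$, there is an index $j$ for which $s_{1j}(b),\ldots,s_{Nj}(b)$ have no common pole outside $S$.}

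\begin{proposition}\label{P.arith}
Assume {\rm (A)} and {\rm (B)}, and let $X/k$ be a smooth projective variety birational to $W$. Then $X(k)$ is Zariski-dense and $X(k')$ is strongly thin.
\end{proposition}

\begin{proof}
The density follows from Proposition \ref{P.geom}(ii).

The classes in $k'^*/k'^{*2}$ having even order at every prime outside $S$ form a finite group, by the finiteness of the class group and the unit theorem. Let $\mathcal C\subset k'^*$ be a set of representatives. For $c\in\mathcal C$ and $1\le j\le m$, let $Y_{j,c}$ be the normalization of $X_{k'}$ in $k'(X)(\sqrt{x_{1j}/c})$. By Proposition \ref{P.geom}(iii), these finitely many double covers are all ramified.

Take a point of $W(k')$, let $b\in U(k')$ be its image, and choose $j$ as in (B). Let $\p\notin S$. For some $i$, the value $s_{ij}(b)$ is $\p$-integral, so $\ord_\p x_{ij}$ is even by Lemma \ref{L.pencil}(i). Since $x_{1j}x_{ij}$ is a square, $\ord_\p x_{1j}$ is even as well. This holds for all $\p\notin S$, so the value of $x_{1j}$ lies in $c\,k'^{*2}$ for some $c\in\mathcal C$.

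Consequently, every $k'$-point of a dense open set common to $X$ and $W$ lifts to a $k'$-point of one of the $Y_{j,c}$.
\end{proof}

\section{Proofs of main results}\label{S.proofs}

In all our applications $B$ is a product of varieties, and for fixed $j$ the functions $s_{1j},\ldots,s_{Nj}$ are non-constant functions on distinct one-dimensional factors. Hypothesis (A) then holds: choose a pole of each function on its own factor, and take for $b_j$ a closed point of $B$ above all of these poles. The varieties $X$ exist by resolution of singularities.

\begin{proof}[Proof of Theorem \ref{T.Q}]
Let $C_1$ and $C_2$ be the smooth projective curves of genus one with equations $z_1^2=2-r_1^4$ and $z_2^2=2r_2^4-1$. They are isomorphic through $(r_1,z_1)=(1/r_2,\,z_2/r_2^2)$. By Lemma \ref{L.Fermat}, the rational points of $B=C_1\times C_2$ are Zariski-dense. Since neither $-1$ nor $2$ is a square in $\Q$, the functions $r_1$ and $r_2$ are regular at every point of $B(\Q)$. Lemma \ref{L.Fermat} now says:
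\begin{equation}\label{E.cop}
\hbox{for every $b\in B(\Q)$, the denominators of $r_1(b)$ and $r_2(b)$ are coprime.}
\end{equation}
The variety \eqref{E.X} is the variety $W$ of \eqref{E.W}, with $m=1$, $N=2$ and $s_{i1}=r_i$. By Proposition \ref{P.geom}, it is a geometrically irreducible fourfold, $X(\Q)$ is dense, and $Y\to X$ is a ramified double cover.

It remains to lift an arbitrary point $\xi\in X(\Q)$, which need not lie in $W$. In the factorial ring $\O_{X,\xi}$ choose a squarefree element $g$ such that $x_1=gh^2$, with $h\in\Q(X)^*$. Over a neighbourhood of $\xi$, the cover $Y$ is given by $t^2=g$. We must show that $g(\xi)$ is a square in $\Q$, and we may assume that $g(\xi)\neq0$.

The rational map $X\dashrightarrow B$ is a morphism, because $X$ is smooth and $B$ is an abelian surface. So $r_1$ and $r_2$ are regular at $\xi$, and their values there satisfy \eqref{E.cop}. Let $X^0$ be a dense open set common to $X$ and $W$ on which $g$ and $h$ are units. As $X$ is smooth, $\xi$ is a limit of points of $X^0(\Q_p)$ for every prime $p$, and also of points of $X^0(\R)$.

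Fix $p$, and choose $i$ with $r_i(\xi)\in\Z_p$. For $\xi'\in X^0(\Q_p)$ close enough to $\xi$, we have $r_i(\xi')\in\Z_p$ and $\ord_p g(\xi')=\ord_p g(\xi)$. By Lemma \ref{L.pencil}(i), $\ord_p x_i(\xi')$ is even. The equation $w^2=x_1x_2$ shows that $\ord_p x_1(\xi')$ is even, and hence so is $\ord_p g(\xi)$. In the same way, Lemma \ref{L.pencil}(ii) gives $g(\xi)>0$. Therefore $g(\xi)$ is a square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.k}]
Let $E/k$ be an elliptic curve of rank $r\ge1$, and let $n\ge 2r+2$. Put
$$
B=E^{r+1}\times\P_{n-2r-2},
$$
so that $B(k)$ is dense. Take $m=1$, $N=r+1$, and let the $s_{i1}$ be the functions of Lemma \ref{L.rank}. That lemma gives (B) for $k'=k$. By Propositions \ref{P.geom} and \ref{P.arith}, a smooth projective model $X$ of $W$ is geometrically irreducible, has dimension $\dim B+r+1=n$, and $X(k)$ is dense and strongly thin. By \cite{KP} or \cite[Thm. 1.1]{Zy}, we may take $r=1$.
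\end{proof}

\begin{proof}[Proof of Theorem \ref{T.tower}]
Take $m=N=r+3$ and $B=E^N$, with the functions $s_{ij}$ of Lemma \ref{L.box}. Since $E(k)$ is infinite, $B(k)$ is dense. The variety $W$ is defined over $k$ and does not depend on $k'$. By Lemma \ref{L.box}, hypothesis (B) holds for every $k'$ with ${\rm rank}\,E(k')\le r$. We conclude by Proposition \ref{P.arith}.
\end{proof}

\section{Simply connected varieties without the Hilbert Property}\label{S.sc}

We begin with the geometry of the varieties \eqref{E.Pell}.

\begin{lemma}\label{L.sc}
The variety $V_N$ is smooth and geometrically irreducible, and $V_N(\C)$ is simply connected.
\end{lemma}

\begin{proof}
The partial derivatives $2a_i$ and $-2db_i$ of the $i$-th equation cannot both vanish on $V_N$. So the map $d:V_N\to\A^1$ is smooth. In particular $V_N$ is smooth, and each of its components dominates $\A^1$. The generic fibre is a product of smooth affine conics, so $V_N$ is geometrically irreducible.

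We shall use the fact that the inclusion of a dense Zariski-open set in a smooth connected complex variety is surjective on fundamental groups. For $N=1$, the map
$$
(b,c)\mapsto(a,b,d)=\bigl(1+b^2c,\ b,\ c\,(2+b^2c)\bigr)
$$
is an isomorphism from $\A^2$ onto the complement in $V_1$ of the line $a=-1$, $b=0$. Its inverse is given by $c=(a-1)/b^2=d/(a+1)$. Hence $V_1(\C)$ is simply connected.

For general $N$, let $V^*\subset V_N(\C)$ be the open set $d\neq0$. It is a locally trivial fibration over $\C^*$, with fibre $(\C^*)^N$ and with the section $a_i=1$, $b_i=0$ (for all $i$). So $\pi_1(V^*)$ is generated by one loop in the section and by one loop in each of the $N$ factors of a fibre. Each of these loops lies in one of the copies of $V_1(\C)$ defined by $a_l=1$, $b_l=0$ for all $l\neq i$. They are therefore all trivial in $V_N(\C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.int}]
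If $d$ is a positive integer and not a square, the conic $a^2-db^2=1$ has infinitely many points over $\Z$. So $V_N(\Z)$ is dense in infinitely many fibres of $V_N\to\A^1$, hence in $V_N$. In view of Lemma \ref{L.sc}, it remains to prove that $V_N(\O_S)$ is thin when $|S|\le N-2$.

For a non-empty subset $I\subset\{1,\ldots,N\}$, define polynomials $a_I,b_I$ in $d,a_i,b_i$, with integer coefficients, by
$$
\prod_{i\in I}(a_i+b_i\tau)=a_I+b_I\tau,\qquad \tau^2=d.
$$
The function $2(a_I+1)$ is not a square in $\overline k(V_N)$. Indeed, the substitution
$$
d=\delta^2,\qquad a_i=\frac{t_i+t_i^{-1}}2,\qquad b_i=\frac{t_i-t_i^{-1}}{2\delta}
$$
turns it into $(t_I+1)^2/t_I$, where $t_I=\prod_{i\in I}t_i$, and this is not a square in $\overline k(\delta,t_1,\ldots,t_N)$. So the square roots of the functions $2(a_I+1)$ define $2^N-1$ covers of $V_N$ of degree $2$. It is enough to show that, at every point of $V_N(\O_S)$ with $d\ne0$, one of these functions takes a value which is a square in $k$.

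Fix a non-zero $d\in\O_S$, and let $U_d$ be the group of elements $a+b\tau$ of $\O_S[\tau]/(\tau^2-d)$ with $a^2-db^2=1$. If $d=\delta^2$ with $\delta\in k$, then $\tau\mapsto\delta$ embeds $U_d$ in $\O_S^*$, which has rank $|S|-1$. Otherwise $U_d$ embeds in the group of $S$-units of $k(\sqrt d)$ of norm $1$ over $k$, which has rank at most
$$
(2|S|-1)-(|S|-1)=|S|.
$$
In both cases the torsion subgroup is cyclic. Hence $U_d/U_d^2$ has dimension at most $|S|+1<N$ over $\F_2$.

Given a point of $V_N(\O_S)$ above $d$, the $N$ elements $a_i+b_i\tau\in U_d$ are thus dependent modulo squares. This means that $a_I+b_I\tau=(\alpha+\beta\tau)^2$ for some non-empty $I$ and some $\alpha+\beta\tau\in U_d$. Then $a_I=\alpha^2+d\beta^2=2\alpha^2-1$, and so $2(a_I+1)=(2\alpha)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P.Kummer}]
Let $E/k$ be an elliptic curve, and suppose that all its quadratic twists $E^d$ have rank at most $N-3$. Let $X$ be a smooth projective model of $E^N/\{\pm1\}$. By a theorem of {\sc Spanier} \cite{Sp}, $X(\C)$ is simply connected. Outside the singular locus, the $k$-points of $E^N/\{\pm1\}$ are the images of the points $(P_1,\ldots,P_N)\in E^d(k)^N$, for $d\in k^*$.

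By Northcott's theorem, only finitely many points of $E$ with abscissa in $k$ are torsion. So some twist has positive rank, and $X(k)$ is dense.

For a non-empty $I\subset\{1,\ldots,N\}$, let $j=\min I$, and let $\phi_I$ be the isogeny of $E^N$ which replaces $P_j$ by $2P_j-\sum_{i\in I,\,i\neq j}P_i$ and leaves the other coordinates unchanged. It has degree $4$ and commutes with $-1$, so it induces a self-map of $E^N/\{\pm1\}$ of degree $4$.

For every $d$, the space $E^d(k)/2E^d(k)$ has dimension $<N$. Hence, given $(P_1,\ldots,P_N)\in E^d(k)^N$, we have $\sum_{i\in I}P_i=2Q$ for some non-empty $I$ and some $Q\in E^d(k)$. Replacing $P_j$ by $Q$, we obtain a point of $E^d(k)^N$ which $\phi_I$ sends to the given one. Thus, outside a proper closed subset, $X(k)$ is covered by the images of the rational points under $2^N-1$ maps of degree $4$. So $X(k)$ is thin, and Question 1 has a negative answer over $k$.
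\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} M. Bhargava, A. Burungale, {\it A Diophantine definition of $\Z$ in $\Q$}, arXiv:2611.16130 (2026).

\bibitem{CDJLZ} P. Corvaja, J. L. Demeio, A. Javanpeykar, D. Lombardo, U. Zannier, {\it On the distribution of rational points on ramified covers of abelian varieties}, Compositio Math. {\bf 158} (2022), 2109--2155.

\bibitem{CZ1} P. Corvaja, U. Zannier, {\it On the Hilbert Property and the fundamental group of algebraic varieties}, Math. Z. {\bf 286} (2017), 579--602.

\bibitem{CZ2} P. Corvaja, U. Zannier, {\it Rational and integral values of rational functions at rational points}, with an appendix by D. Masser, arXiv:2608.28255 (2026).

\bibitem{De} J. L. Demeio, {\it Elliptic fibrations and Hilbert Property}, arXiv:1808.09808 (2018).

\bibitem{FJ} A. Fehm, A. Javanpeykar, {\it Hilbert properties of varieties}, arXiv:2511.18431 (2025).

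\bibitem{HT} B. Hassett, Yu. Tschinkel, {\it Density of integral points on algebraic varieties}, in: Rational points on algebraic varieties, Progr. Math. {\bf 199}, Birkh\"auser, 2001.

\bibitem{HP} D. Holmes, R. Pannekoek, {\it The Brauer--Manin obstruction on Kummer varieties and ranks of twists of abelian varieties}, arXiv:1404.3641 (2014).

\bibitem{Ja} A. Javanpeykar, {\it Hilbert irreducibility for varieties with a nef tangent bundle}, arXiv:2204.12828 (2022).

\bibitem{Ka} K. Kato, {\it $p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque {\bf 295} (2004), 117--290.

\bibitem{KP} P. Koymans, C. Pagano, {\it Elliptic curves of rank one over number fields}, arXiv:2505.16910 (2025).

\bibitem{KPV} A. Kozachinskiy, H. Pasten, X. Vidaux, {\it Why should $\Z$ be Diophantine in $\Q$?}, arXiv:2611.17124 (2026).

\bibitem{OA} OpenAI, {\it Hilbert's tenth problem over the rational numbers}, preprint (2026).

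\bibitem{PPVW} J. Park, B. Poonen, J. Voight, M. M. Wood, {\it A heuristic for boundedness of ranks of elliptic curves}, J. Eur. Math. Soc. {\bf 21} (2019), 2859--2903.

\bibitem{Pe} S. Petersen, {\it Fibration theorems for varieties with the weak Hilbert property}, arXiv:2510.24479 (2025).

\bibitem{ST} J. H. Silverman, J. Tate, {\it Rational points on elliptic curves}, Springer, 1992.

\bibitem{Sp} E. Spanier, {\it The homology of Kummer manifolds}, Proc. Amer. Math. Soc. {\bf 7} (1956), 155--160.

\bibitem{We} A. Weil, {\it Number theory: an approach through history from Hammurapi to Legendre}, Birkh\"auser, 1984.

\bibitem{ZQ} $\Z\Q$ Diophantine Project contributors, {\it $\Z$ is Diophantine in $\Q$}, preprint (2026), github.com/elliotglazer/diophantine-z-q.

\bibitem{Zy} D. Zywina, {\it Rank one elliptic curves and rank stability}, arXiv:2505.16960 (2025).

\end{thebibliography}

\end{document}
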